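# Absolutely continuous spectrum implies GOE statistics on sparse random graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $H=A+V$, where $A$ is the adjacency matrix of the Erdős–Rényi graph $G(N,d/N)$ or of a random $d$-regular graph, $d$ is fixed, and $V$ is an i.i.d. potential. In the regular case $V$ has a bounded density; in the Erdős–Rényi case it may vanish. We prove that at typical energies throughout the absolutely continuous spectrum of the limiting tree, the eigenvalues of the giant component have GOE local statistics and the eigenvectors are fully delocalized. The degree need not be large and the disorder need not be weak. In particular, bulk universality holds for Erdős–Rényi graphs of large constant average degree.

## 1. Introduction

### 1.1 The problem and previous results

T. Shcherbina [S] proved that a diagonal matrix plus a GUE matrix has sine-kernel statistics throughout the bulk of its spectrum. That ensemble is a mean-field version of the Anderson model. When the hopping matrix has only boundedly many entries per row, localization can occur. The conjecture is then that random matrix statistics hold wherever the infinite-volume operator has absolutely continuous spectrum.

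For sparse random matrices this prediction goes back to Mirlin and Fyodorov [MF]; for random regular graphs see Aizenman and Warzel [AW1]. Physicists have also debated whether part of the absolutely continuous spectrum is a "non-ergodic extended phase", with eigenvectors living on $o(N)$ vertices [DAKS, TMS].

The best previous results known to me are these.

* **Erdős–Rényi graphs.** Henheik and Knowles [HK] proved bulk universality for average degree at least $(\log N)^{2+\varepsilon}$.
* **Regular graphs without potential.** OpenAI [O1] and He, Huang and Wang [HHW] proved it for every fixed $d\ge3$.
* **Regular graphs with potential.** OpenAI [O2] proved it for sufficiently weak uniform disorder, at energies inside the unperturbed band $(-2\sqrt{d-1},2\sqrt{d-1})$.
* **Eigenvectors.** Beyond weak disorder, delocalization was known in forms averaged over many eigenvectors [AS, LL].

### 1.2 Results

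Let $H=A+\operatorname{diag}(V_1,\dots,V_N)$. The $V_v$ are i.i.d., independent of the graph $\mathcal G$, and $\mathbb E|V|^\kappa<\infty$ for some $\kappa\in(0,1]$. We treat two models, with $d$ fixed.

* **(ER)** $\mathcal G=G(N,d/N)$ with $d>1$, and $\mathcal C$ is the largest component. There is no further assumption on $V$.
* **(RR)** $\mathcal G$ is a uniform simple $d$-regular graph with $d\ge3$, and $\mathcal C=\mathcal G$. The law of $V$ has a bounded density.

Let $(T,o)$ be the Poisson$(d)$ Galton–Watson tree or the $d$-regular tree, with i.i.d. potential. Let $H_T$ be the corresponding operator and $g_{xy}(z)$ its Green function. Put
$$\rho(E)=\frac1\pi\,\mathbb E\,\Im g_{oo}(E+i0),\qquad \Sigma=\{E:\rho(E)>0\}.$$
Thus $\Sigma$ is the essential support of the absolutely continuous spectrum.

Let $\lambda_k$ be the eigenvalues of $H$ restricted to $\mathcal C$. Let $\psi_k$ be real orthogonal eigenvectors, extended by zero, with $\|\psi_k\|^2=N$. Throughout, $\gamma$ is an independent standard normal variable. For $E\in\Sigma$ define
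$$\Xi_{N,E}=\sum_k\delta_{\pi\rho(E)N(\lambda_k-E)},$$
$$\mathcal D_{N,E,L}=\max_{k:\,|\lambda_k-E|\le L/N}\ \mathcal W_2\Big(\frac1N\sum_v\delta_{\psi_k(v)},\ \operatorname{Law}\Big(\gamma\sqrt{\tfrac{\Im g_{oo}(E+i0)}{\pi\rho(E)}}\Big)\Big).$$
Here $\mathcal W_2$ is the quadratic Wasserstein distance and an empty maximum is $0$. Let $\mathrm{Sine}_1$ be the GOE bulk process of intensity $1/\pi$. For $0\le f\in C_c(\mathbb R)$ and $L>0$ set
$$\mathrm{err}_N(E)=\big|\mathbb Ee^{-\Xi_{N,E}(f)}-\mathbb Ee^{-\mathrm{Sine}_1(f)}\big|+\mathbb E\min(1,\mathcal D_{N,E,L}).$$

**Theorem 1.**

(a) *In either model, suppose $V$ has a bounded density. Then for Lebesgue-almost every $E\in\Sigma$, $\mathrm{err}_N(E)\to0$ for all $f$ and $L$. In particular $\Xi_{N,E}$ converges in distribution to $\mathrm{Sine}_1$.*

(b) *In model* (ER) *with any potential, $\int_\Sigma\mathrm{err}_N(E)\rho(E)\,dE\to0$ for all $f$ and $L$. If $V=0$, the same holds with $\mathcal C$ replaced by the whole graph.*

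Convergence in $\mathcal W_2$ implies that no set of $o(N)$ vertices carries a positive fraction of the mass of these eigenvectors. In this sense $\Sigma$ contains no non-ergodic extended phase.

For the regular tree, $\Sigma$ is nontrivial at weak disorder [K], can extend beyond the unperturbed band [AW2], and has been located for large degree [AgL]. Theorem 1 applies in all of these regions. For the Poisson tree with $V=0$ and large $d$, absolutely continuous spectrum was found in [AB]. In Section 7 we prove the following form, which covers the bulk of the deformed semicircle law.

**Proposition 2.** *In model* (ER) *let $V=\sqrt d\,h$, where $h$ has a fixed law $N^{(0)}$. Let $I$ be a compact interval on which the free convolution of $N^{(0)}$ with the semicircle law has positive density. Then for all $d\ge d_0(I,N^{(0)})$, almost every point of $\sqrt d\,I$ lies in $\Sigma$.*

So the universality found in [S] persists, in the real symmetry class, when the Gaussian matrix is replaced by one of bounded average degree. Taking $h=0$ gives:

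**Corollary 3.** *For every $\varepsilon>0$ and every fixed $d\ge d_0(\varepsilon)$, the local eigenvalue process of the adjacency matrix of $G(N,d/N)$ converges to $\mathrm{Sine}_1$, in Lebesgue measure over the energies $|E|\le(2-\varepsilon)\sqrt d$.*

We obtain no rates and say nothing about energies outside $\Sigma$. Part (a) concerns almost every energy, whereas [O2] covers every energy in its range.

### 1.3 Method and inputs

The usual order of proof is reversed.

1. We first classify almost eigenvectors, using no local law (Section 3).
2. We deduce the local law from this classification and a change of the operator at one vertex (Section 4). This replaces the stability analysis of the cavity equation, which is where earlier work needs weak disorder.
3. The same one-vertex change gives a rotation symmetry of the microscopic limit, and hence the loop equations (Section 5).

Step 1 builds on the entropy method of Backhausz and Szegedy [BS]. Noise with covariance $\Im G$ appears in [DM, HHW], and conditioning the entropy on the potential appears in [O2]. Loop equations are derived from a measure-preserving flow in [HHW].

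The one substantial external input is the following. Herglotz functions are extended to the lower half-plane by reflection.

**Theorem BH** (Bourgade–Huang [BH, Theorem 1.5], case $\beta=1$). *Let $s$ be a random Herglotz function whose representing measure is a locally finite counting measure $\Xi$. Suppose that each $s(w)$ has all moments finite, and that*
$$\mathbb E\Big[\big(1+s(z)^2+s'(z)\big)F+2\sum_j\frac{\partial F}{\partial s(w_j)}\,\partial_{w_j}\frac{s(z)-s(w_j)}{z-w_j}\Big]=0\tag{1.1}$$
*for all $p\ge0$, all $z,w_1,\dots,w_p\in\mathbb C\setminus\mathbb R$ and $F=\prod_js(w_j)$. Then $\Xi$ has the law of $\mathrm{Sine}_1$.*

## 2. The limiting tree

### 2.1 Conventions and standard facts

Give each vertex the mark $(V_v,U_v)$, where the $U_v$ are independent uniform labels whose only role is to remove automorphisms. The symbols $\mathcal G$ and $T$ include the marks. In $\mathcal G$, $o$ is a uniform vertex. The *empirical law* of an object attached to $o$ is its law over the choice of $o$ alone. Write $G(z)=(H-z)^{-1}$, and let $\mu_x$ be the spectral measure of $H_T$ at $x$.

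We use the following standard facts [AL, vdH].

* The empirical law of $(\mathcal G,o,1_{o\in\mathcal C})$ converges in probability, in the local topology, to the law of $(T,o,1_{|T|=\infty})$.
* Local limits satisfy the mass transport principle $\mathbb E\sum_xf(o,x)=\mathbb E\sum_xf(x,o)$. In particular, what holds a.s. at the root holds a.s. at every vertex.
* For a directed edge $e=(x,y)$ with reversal $\bar e$, the *branch* $T_e$ is the component of $y$ in $T\setminus\{x\}$. The branches at $o$ are i.i.d. Galton–Watson trees. Seen from a typical path of length $n$, the tree is that path with independent branches attached. In particular the two sides of a typical edge are independent branches.

Call a vertex with at least three infinite branches a *junction*. The infinite lines of descent form a Galton–Watson tree without leaves. Hence every infinite branch contains a junction, and in (ER) it contains vertices with arbitrarily many infinite branches.

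Let $\Gamma_e(z)$ be the Green function of $T_e$ at $y$. Sums $\sum_e$ run over the edges leaving $o$. The resolvent identity gives, for $e=(x,y)$,
$$\frac1{g_{oo}}=V_o-z-\sum_e\Gamma_e,\qquad g_{xx}=\frac{\Gamma_{\bar e}}{1-\Gamma_e\Gamma_{\bar e}},\qquad g_{yu}+\Gamma_eg_{xu}=1_{u\in T_e}\,g^{T_e}_{yu}.\tag{2.1}$$
Each $\Gamma_e$ satisfies the first identity inside its own branch.

We also use the following consequence of the Gaussian Poincaré inequality.

**(P)** Let a Gaussian field on $\mathcal G$ have covariance $\Im G(E+i\eta)\le1/\eta$. Take a local function that is Lipschitz in the field and supported on balls of bounded degree. Its average over $o$ has variance $O(1/(N\eta))$.

**Lemma 2.1.**

(i) *$H_T$ is a.s. essentially self-adjoint on finitely supported functions.*

(ii) *For all but countably many $E$, there is no nonzero function $\phi(T,o)$ with $\mathbb E\phi^2<\infty$ and $H_T\phi(T,\cdot)=E\phi(T,\cdot)$.*

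(iii) *A function of $T$ that does not depend on the root is a.s. constant on $\{|T|=\infty\}$.*

*Proof.* Give the edge $xy$ length $1/(\deg x+\deg y)$. Balls in the resulting metric are finite. This is clear for (RR). In (ER), the expected number of $n$-step paths from $o$ with degree sum above $Kn$ is $d^n\,\mathbb P(2n+\mathrm{Poi}((n+1)d)>Kn)$, which is summable for large $K$. All other $n$-step paths have length at least $n/(2K)$.

If $\chi$ is $1/R$-Lipschitz in this metric, then $\sum_{y\sim x}|\chi(x)-\chi(y)|\le1/R$.

(i) Suppose $f\in\ell^2$ and $H_Tf=\pm if$. For finitely supported $\chi\ge0$ as above,
$$\sum\chi|f|^2=|\Im\langle\chi f,H_Tf\rangle|\le\|f\|^2/R.$$
Taking $R=2$ and $\chi\uparrow1$ gives $f=0$.

(ii) Let $\phi_1,\phi_2$ be such functions for $E_1\ne E_2$. Take $\chi=\min(1,\operatorname{dist}(\cdot,\{\deg>D\})/R)$. Since $\chi\deg\le D$, the sums below are absolutely integrable, and mass transport gives
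$$(E_1-E_2)\,\mathbb E[(\chi\phi_1\phi_2)(o)]=\mathbb E\sum_{y\sim o}(\chi(o)-\chi(y))\phi_1(y)\phi_2(o).$$
The right side is at most $\|\phi_1\|_2\|\phi_2\|_2/R$ in modulus. Let $D\to\infty$ and then $R\to\infty$. This shows $\phi_1\perp\phi_2$, and $L^2$ is separable.

(iii) Let $Z_n$ be the size of generation $n$. Then $Z_n/\mathbb EZ_n\to Z$ in $L^2$, and $\{Z>0\}=\{|T|=\infty\}$ a.s. The form
$$\langle f,f'\rangle_n=\frac1{\mathbb EZ_n}\mathbb E\sum_{|x|=n}f(T,o)f'(T,x)$$
is symmetric and bounded by $C\|f\|_2\|f'\|_\infty$. For bounded local $f$, independence of the two ends of a long path gives $\langle f,f\rangle_n\to(\mathbb EZf)^2$. By approximation this holds for all bounded $f$. If $f$ does not depend on the root, the limit is also $\mathbb EZf^2$. So $f$ is constant on $\{Z>0\}$. ∎

By (i), spectral measures and resolvent entries at a fixed $z\in\mathbb C_+$ converge under local convergence.

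### 2.2 Regular energies

Call $E\in\Sigma$ *regular* if:

* **(R1)** $\rho(E)<\infty$, and a.s. all $g_{xx}(E+i0)$ and $\Gamma_e(E+i0)$ exist and are finite and nonzero.
* **(R2)** A.s. $E$ is not an eigenvalue of the restriction of $H_T$ to any finite set. Also $\mathbb P(V_1+V_2=2E)=0$.
* **(R3)** $E$ is not exceptional in Lemma 2.1(ii).

By Fubini's theorem, almost every $E\in\Sigma$ is regular. Once a regular $E$ is fixed, tree Green functions are evaluated at $E+i0$ unless another spectral parameter is specified.

**Lemma 2.2.** *Let $E$ be regular. Almost surely, $\Im\Gamma_e>0$ exactly when $T_e$ is infinite, and $\Im g_{xx}>0$ exactly when $T$ is infinite. If $T$ is infinite, it contains adjacent junctions $x,y$ with $\Im g_{xy}\ne0$.*

*Proof.* By (2.1), $\Gamma_e$ is real exactly when the Green functions of all its child branches are real. So $\mathbb P(\Im\Gamma_e=0)$ is a fixed point of the offspring generating function. It is not $1$, because $\rho(E)>0$, so it is the extinction probability. Finite branches have real $\Gamma_e$. This proves the first sentence.

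By (2.1), $\Im g_{xy}=0$ if and only if $\Gamma_e\Gamma_{\bar e}$ is real. For a typical edge between two junctions, $\Gamma_e$ and $\Gamma_{\bar e}$ are i.i.d., each coming from a branch conditioned to have at least two infinite child branches. If their product were a.s. real, each would be a.s. purely imaginary.

This is impossible. Resampling the potential at the root of the branch (RR), or attaching a leaf there (ER), gives an absolutely continuous law and changes $\Re(1/\Gamma_e)$. So a suitable edge exists with positive probability. By Lemma 2.1(iii) it exists a.s. on $\{|T|=\infty\}$. ∎

## 3. Almost eigenvectors are Gaussian

**Theorem 3.1.** *Let $E$ be regular. Let $\psi\in\mathbb R^N$ be random vectors, with arbitrary dependence on $\mathcal G$, such that $\|\psi\|^2/N$ is tight and $\|(H-E)\psi\|^2/N\to0$ in probability. Then every subsequential distributional limit of the empirical law of $(\mathcal G,o,\psi_o)$ is a.s. of the form*
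$$Q_\sigma=\operatorname{Law}\big(T,o,\sigma\gamma\sqrt{\Im g_{oo}}\big),\qquad\sigma\in[0,\infty).$$

### Step 0: reduction

Pass to a subsequence along which $\|\psi\|^2/N$ and the empirical law of $(\mathcal G,o,\psi)$ converge jointly in distribution. Here the whole field $\psi$ is regarded as a marking. Fix a point in the support of the limit, and let $\nu$ be its measure component. It suffices to show that $(T,o,\psi_o)$ has law $Q_\sigma$ under $\nu$, for some $\sigma$.

By a diagonal argument there are events $\mathcal E_N$ of probability at least $1/N$ on which, uniformly, the empirical law tends to $\nu$, $\|(H-E)\psi\|^2=o(N)$, and
$$\sum_v\big(\psi_v^2+\deg(v)^2+|V_v|^\kappa\big)\le CN.\tag{3.1}$$
Under $\nu$ the tree has its usual law, $\mathbb E\psi_o^2<\infty$, and $H_T\psi=E\psi$ pointwise. By mass transport, the conditional law of $\psi$ given $T$ does not depend on the root.

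Choose a degree sequence given which $\mathcal E_N$ still has probability at least $1/N$, and condition on both. Let $M=dN/2+o(N)$ be the number of edges. Order the edges at each vertex uniformly at random, so that the graph becomes a pairing $\mathfrak p$ of $2M$ half-edges. By (3.1), a uniform pairing is simple with probability bounded below [J]. Hence the conditioned law of the pairing and the marks has density at most $CN$ with respect to a uniform pairing with i.i.d. marks.

### Step 1: an entropy inequality

In Steps 1–3, fix $\eta>0$ and evaluate all Green functions at $z=E+i\eta$. Let $\zeta$ be an independent field of i.i.d. standard complex Gaussians, and put
$$\xi=\sqrt\eta\,(H-z)^{-1}\zeta,\qquad Y=\psi+\xi,$$
both on $\mathcal G$ and on $T$. On $\mathcal G$ the covariance of $\xi$ is $\Im G(z)$. By (P), the empirical law of $(\mathcal G,o,Y)$ converges in probability to the law of $(T,o,Y)$.

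Let $Y_\star$ be the restriction of $Y$ to $o$ and its neighbours, and $Y_e$ its restriction to the ends of $e$. Write $\mathsf H$ for Shannon entropy. Write $\mathsf h_{\mathcal G}$ and $\mathsf h_T$ for the differential entropy of a conditional law given $\mathcal G$ or $T$. We claim that
$$\limsup_N\frac1N\mathbb E\,\mathsf h_{\mathcal G}(\xi)\le\mathbb E\Big[\mathsf h_T(Y_\star)-\frac12\sum_e\mathsf h_T(Y_e)\Big].\tag{3.2}$$

Take increasing finite partitions of the mark space that generate its Borel sets and whose cells have null boundaries. Fix the $n$-th partition. The *type* $\mathrm{tp}(e)$ consists of the first $n$ generations of the tree of non-backtracking walks starting with $e$, with two modifications. Marks are replaced by their cells, and each vertex with more than $n$ children is replaced, together with its descendants, by a special symbol.

There are finitely many types. For $e=(x,y)$, the type of $\bar e$ is determined by the cell of $x$ and the types of the other edges leaving $x$.

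Let $[\,\cdot\,]$ denote rounding to a square grid of dyadic mesh $\varepsilon$. With neighbours listed in half-edge order, put
$$S_x=\Big(\mathrm{cell}(x),\,[Y_x],\,\big(\mathrm{tp}(x,y),[Y_y]\big)_{y\sim x}\Big),\qquad S=(S_x)_x.$$
We estimate the three terms in $\mathsf H(\mathfrak p,S)=\mathsf H(S)+\mathsf H(\mathfrak p\mid S)$. The Shannon entropies on the right sides of (3.3)–(3.5) refer to the limiting tree.

*The joint entropy.* The density bound of Step 0 bounds the entropy of the pairing and the cells from below. For the remaining entropy of $[Y]$, condition also on $\mathcal G$ and $\psi$. This gives
$$\mathsf H(\mathfrak p,S)\ge\log(2M-1)!!+N\mathsf H(\mathrm{cell})+\mathbb E\,\mathsf h_{\mathcal G}(\xi)-2N\log\varepsilon-o(N).\tag{3.3}$$

*The stars.* Subadditivity and concavity give $\mathsf H(S)\le N\mathsf H(S_o\mid\deg o)$. There is a probability $q$ on the countable set of star values with
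$$-\log q(S_o)\le C\sum_{x\in\star}\big(1+\log(1+|Y_x|)\big).$$
By (3.1) and Hölder's inequality, the right side is bounded in $L^{4/3}$. Entropy equals $\mathbb E[-\log q]$ minus a relative entropy, so it is upper semicontinuous along our sequence. Let $\mathcal F_n$ be generated by the cell of $o$ and the ordered list of types at $o$. The branches are i.i.d., so
$$\mathsf H(S)\le N\big\{\mathsf H(\mathrm{cell})+d\,\mathsf H(\mathrm{tp})+\mathsf H([Y_\star]\mid\mathcal F_n)\big\}+o(N).\tag{3.4}$$

*The pairing.* The data $S$ determine the colour $(\mathrm{tp}(e),\mathrm{tp}(\bar e),[Y_x],[Y_y])$ of each half-edge $e=(x,y)$. A half-edge must be paired with one of the reversed colour. First truncate $[Y]$ so that there are finitely many colours, and let $n_a$ half-edges have colour $a$.

The number of compatible pairings is a product of factors $n_a!$, one for each pair of distinct mutually reversed colours, and $(n_a-1)!!$, one for each self-reversed colour. By Stirling's formula its logarithm is
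$$\log(2M-1)!!+M\sum_a\frac{n_a}{2M}\log\frac{n_a}{2M}+O(\log N).$$
Let $N\to\infty$ and then remove the truncation. The two types at a typical edge are independent, and further conditioning on $T$ only lowers the entropy of $[Y_e]$. Therefore
$$\mathsf H(\mathfrak p\mid S)\le\log(2M-1)!!-N\Big\{d\,\mathsf H(\mathrm{tp})+\frac12\mathbb E\sum_e\mathsf h_T(Y_e)-2d\log\varepsilon\Big\}+o(N).\tag{3.5}$$

Combining (3.3)–(3.5), the left side of (3.2) is at most
$$\mathsf H([Y_\star]\mid\mathcal F_n)+2(d+1)\log\varepsilon-\frac12\mathbb E\sum_e\mathsf h_T(Y_e).$$
As $n\to\infty$, the first term decreases to $\mathsf H([Y_\star]\mid T)$. As $\varepsilon\downarrow0$, the first two terms then decrease to $\mathbb E\,\mathsf h_T(Y_\star)$. This proves (3.2).

### Step 2: pure noise gives equality

For a field $f$ on $T$ and $e=(x,y)$, define
$$a_e(f)=\frac{f_y+\Gamma_ef_x}{\sqrt{\Im\Gamma_e}},\qquad a_0(f)=\frac{((H_T-z)f)_o}{\sqrt\eta}.$$
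By (2.1) and the Ward identity, $a_e(\xi)$ is a standard complex Gaussian depending only on $\zeta|_{T_e}$. Also $a_0(\xi)=\zeta_o$.

The functionals $(a_0,(a_e)_e)$ are coordinates on the star, and $(a_e,a_{\bar e})$ are coordinates on an edge. Before normalization, their determinants have modulus $|g_{oo}|^{-1}$ and $|1-\Gamma_e\Gamma_{\bar e}|$. **In both coordinate systems the noise is i.i.d. standard.**

The terms $\log\Im\Gamma_e$ cancel by mass transport, leaving
$$\mathbb E\Big[\mathsf h_T(\xi_\star)-\frac12\sum_e\mathsf h_T(\xi_e)\Big]=1+\log(\pi\eta)-2\mathcal B(z),$$
$$\mathcal B(z)=-\mathbb E\Big[\log|g_{oo}|+\frac12\sum_e\log|1-\Gamma_e\Gamma_{\bar e}|\Big].$$
All these logarithms are integrable, since $\eta>0$ and $\mathbb E\log(1+|V|)<\infty$. By (2.1) and mass transport,
$$2\partial_z\mathcal B=\mathbb E\Big[-g_{oo}\Big(1+\sum_e\Gamma_e'\Big)+\sum_e\Gamma'_e\,g_{oo}\Big]=-\mathbb Eg_{oo}.$$
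Moreover $\mathcal B(iy)=\log y+o(1)$ as $y\to\infty$. Hence $\mathcal B(z)=\mathbb E\int\log|x-z|\,\mu_o(dx)$.

On the finite graph,
$$\frac1N\mathsf h_{\mathcal G}(\xi)=1+\log(\pi\eta)-\frac2N\log|\det(H-z)|.$$
This converges to $1+\log(\pi\eta)-2\mathcal B(z)$, by local convergence and the bound $\operatorname{Tr}|H|^\kappa\le\sum_v\|H\delta_v\|^\kappa\le CN$.

Subtract this identity from (3.2). With $\mathsf I_T$ denoting mutual information given $T$, we obtain
$$\mathbb E\Big[\mathsf I_T(\psi;Y_\star)-\frac12\sum_e\mathsf I_T(\psi;Y_e)\Big]\ge0.\tag{3.6}$$
Both terms have finite expectation, by the Gaussian maximum entropy bound.

### Step 3: the star predicts no better than the edge

We use the following identity [GSV]. If $\alpha$ is a square-integrable complex random vector and $Z$ is independent standard noise, then
$$\mathsf I(\alpha;\alpha+Z)=\int_0^1\mathbb E\big|\alpha-\mathbb E[\alpha\mid\sqrt t\,\alpha+Z]\big|^2dt.$$

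Put $\alpha_e=a_e(\psi)$ and $Y^t=\sqrt t\,\psi+\xi$. Let $\hat\alpha^\star_e=\mathbb E[\alpha_e\mid T,Y^t_\star]$ and $\hat\alpha_e=\mathbb E[\alpha_e\mid T,Y_e^t]$. Apply the identity to both terms of (3.6), in the coordinates of Step 2.

The coordinate $a_0(\psi)=-i\sqrt\eta\,\psi_o$ contributes at most $\eta\,\mathbb E\psi_o^2$. By mass transport, the two coordinates of an edge contribute equally. Thus
$$0\le\eta\,\mathbb E\psi_o^2+\int_0^1\mathbb E\sum_e\big(|\alpha_e-\hat\alpha_e^\star|^2-|\alpha_e-\hat\alpha_e|^2\big)dt.$$
The edge is part of the star, so Pythagoras' theorem gives
$$\int_0^1\mathbb E\sum_e|\hat\alpha_e^\star-\hat\alpha_e|^2\,dt\le\eta\,\mathbb E\psi_o^2.\tag{3.7}$$

### Step 4: the law at a junction

Condition on $T$, and suppose $o$ is a junction with infinite branches $j=1,\dots,k$, where $k\ge3$. The star observation has coordinates $y_e=\sqrt t\,a_e(\psi)+Z_e$ and $y_0=\sqrt t\,a_0(\psi)+Z_0$. Observing the edge $j$ is equivalent to observing $y_j$ and
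$$-Y_o^t/g_{oo}=\sum_e\sqrt{\Im\Gamma_e}\;y_e-\sqrt\eta\,y_0.$$

Let $\eta\downarrow0$. For a finite branch $e=(o,v)$, (R2) gives $\psi_v=-\Gamma_e(E)\psi_o$. Hence $a_e(\psi)=O(\sqrt\eta)\,\psi_o$ and $\Im\Gamma_e\to0$. So the finite branches and the coordinate $y_0$ drop out. On the infinite branches, put
$$c_j=\sqrt{\Im\Gamma_j}>0,\qquad\alpha_j=\frac{\psi_j+\Gamma_j\psi_o}{c_j},\qquad y=\sqrt t\,\alpha+Z\in\mathbb C^k,$$
with Green functions now at $E+i0$.

By Bayes' formula and dominated convergence, the conditional expectations in (3.7) converge pointwise in $(\psi,Z)$. Fatou's lemma then gives, for almost every $T$ and $t\in(0,1)$,
$$\mathbb E[\alpha_j\mid y]=\mathbb E[\alpha_j\mid y_j,\ c\cdot y]\qquad(1\le j\le k).\tag{3.8}$$
Fix such a $t$. By continuity, (3.8) holds for every $y$.

The eigenvalue equation at $o$ says $c\cdot\alpha=-\psi_o/g_{oo}$. Since $\psi$ is real, $\Im\alpha=\psi_oc$. Hence
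$$\alpha=r-\frac{\psi_o}{|c|^2g_{oo}}\,c,\qquad r\in c^\perp\subset\mathbb R^k.$$
For $a\in\mathbb R$ and $b\in c^\perp$ define
$$\Lambda(a,b)=\log\mathbb E\exp\big(a\psi_o+b\cdot r-t|\alpha|^2\big).$$
The posterior mean of $(\psi_o,r)$ given $y$ is $\nabla\Lambda(a,b)$. Here $a$ is a nonzero real-linear function of $c\cdot y$, and $b$ is $2\sqrt t$ times the projection of $\Re y$ onto $c^\perp$.

The variable $\alpha_j$ determines $(\psi_o,r_j)$ real-linearly. So (3.8) says that, for fixed $a$, both $\partial_a\Lambda$ and $(\nabla_b\Lambda)_j$ depend on $b$ only through $b_j$.

Since $k\ge3$, any two coordinates $b_j,b_l$ vary independently on $c^\perp$. Thus $\partial_a\Lambda$ does not depend on $b$. It follows that $\Lambda=\Lambda_0(a)+\Lambda_1(b)$, with $(\nabla\Lambda_1)_j=\varphi_j(b_j)$ and $\sum_jc_j\varphi_j(b_j)=0$. Differentiate the last identity along the direction in $c^\perp$ supported on $\{j,l\}$. This gives $\varphi_j'(b_j)=\varphi_l'(b_l)$, so all the $\varphi'_j$ equal one constant.

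Under the law tilted by $e^{-t|\alpha|^2}$, therefore, $r$ is independent of $\psi_o$ and is Gaussian with scalar covariance on $c^\perp$, possibly zero. Since $|\alpha|^2=|r|^2+\mathrm{const}\cdot\psi_o^2$, undoing the tilt preserves these properties. We have proved:

> $(\ast)$ Given $T$, at every junction $x$ the vector $r$ is independent of $\psi_x$ and is Gaussian, with covariance $\ell_x$ times the identity on $c^\perp$, for some $\ell_x\ge0$.

### Step 5: gluing

Let $\Psi$ be the centred real Gaussian field on $T$ with covariance $\Im g_{xy}$. It solves $H_T\Psi=E\Psi$. Letting $\eta\downarrow0$ in Step 2 shows that its vector $\alpha$ satisfies $\mathbb E\alpha\alpha^*=I$. So $\Psi$ satisfies $(\ast)$ with $\ell_x=1$.

Let $x,y$ be consecutive junctions. Let $U$ be the finite set of vertices strictly between them, including finite side branches. Consider the real functions $f$ on $U\cup\{x,y\}$ that solve the eigenvalue equation on $U$. By (R2) they form a plane with coordinates $(f_x,f_y)$.

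Give the dual plane the inner product defined by the covariance of $\Psi$. Let $r^x$ be the coordinate of $r$ at $x$ in the direction of $y$, and define $r^y$ symmetrically. Then $(f_x,r^x)$ and $(f_y,r^y)$ are two orthogonal bases of the dual plane. Since $f_x$ and $f_y$ are not proportional,
$$r^y=af_x+br^x\quad\text{with }a\ne0.$$

Evaluate this at $\psi$. By $(\ast)$, both $r^y$ and $r^x$ are Gaussian, and $\psi_x$ is independent of $r^x$. Dividing characteristic functions shows that $\psi_x$ is Gaussian. So $\psi$ is Gaussian on $U\cup\{x,y\}$.

Write $\operatorname{Var}(\psi_x\mid T)=\sigma_x^2\,\Im g_{xx}$. The covariance form of $\psi$ on the dual plane is diagonal in both bases. Its eigenvalues are therefore $\{\sigma_x^2,\ell_x\}=\{\sigma_y^2,\ell_y\}$, and this unordered pair is the same at all junctions.

At the edge provided by Lemma 2.2, $f_x$ and $f_y$ are neither parallel nor orthogonal. The two eigenvalues must then be equal. By Lemma 2.1(iii), their common value is a deterministic constant $\sigma^2$.

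Every vertex of an infinite $T$ lies in one of the sets $U\cup\{x,y\}$ or in a finite branch at a junction $x$. On such a branch, every solution is a fixed multiple of its value at $x$. So, given $T$, the variable $\psi_o$ is Gaussian with variance $\sigma^2\Im g_{oo}$. If $T$ is finite, this holds because $\psi=0$ by (R2).

Finally, $\phi(T,o)=\mathbb E[\psi_o\mid T]$ is a square-integrable solution of the eigenvalue equation. It vanishes by (R3). This proves Theorem 3.1. ∎

## 4. The local law

In Sections 4 and 5, $E$ is regular, $E_N\to E$ is deterministic, and we assume
$$\sup_{\eta\ge1/N}\frac1N\Im\operatorname{Tr}G(E_N+i\eta)\quad\text{is tight.}\tag{H1}$$
Choose $\eta_+\to0$, with $\eta_+\ge N^{-1/2}$, so slowly that $g^N:=G_{oo}(E_N+i\eta_+)$ has the following property. The empirical law of $(\mathcal G,o,g^N)$ converges in probability to the law of $(T,o,g_{oo})$.

### 4.1 A move at one vertex

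In (RR), replace $V_o$ by an independent copy $V_o'$, and put $\tau=V_o'-V_o$. In (ER), join $o$ to a uniformly chosen isolated vertex $u\ne o$, and put $\tau=1/(E-V_u)$. Tildes denote quantities after the move. In both cases $\tau\ne0$ a.s., and
$$1/\widetilde G_{oo}(z)=1/G_{oo}(z)+\tau+o(1)\qquad(z\to E).\tag{4.1}$$

**(M)** *Up to $o(1)$ in total variation, $(\widetilde{\mathcal G},o)$ has the law of $(\mathcal G,o)$ weighted by a uniformly integrable function of the ball of radius two around $o$. To the same accuracy, the law of $\tau$ given $(\widetilde{\mathcal G},o)$ depends only on that ball.*

In (RR) the weight is $1$. In (ER), adding an edge multiplies the probability of a graph by $(1+o(1))d/N$, and there are $(e^{-d}+o(1))N$ isolated vertices. So the weight is $e^d/d$ times the number of leaves adjacent to $o$, and $u$ is uniform among those leaves.

In particular, a statement about $(\mathcal G,o)$ that holds with probability tending to one still does so after the move.

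### 4.2 The local law on all scales $\eta\gg1/N$

**Proposition 4.1.** *Assume* (H1). *If $\eta_-\le N^{-1/2}$ and $N\eta_-\to\infty$, then*
$$\big(G_{oo}(E_N+i\eta_-)-g^N\big)1_{o\in\mathcal C}\to0\quad\text{in probability.}$$

*Proof.* Put
$$D(\eta)=\frac1N\sum_v\frac{\Im G_{vv}(E_N+i\eta)}{1+\Im G_{vv}(E_N+i\eta)},\qquad\Delta(\sigma)=\mathbb E\frac{\sigma^2\Im g_{oo}}{1+\sigma^2\Im g_{oo}}.$$
The function $\Delta$ is continuous and strictly increasing, and $D(\eta_+)\to\Delta(1)$ in probability.

*A stopping scale that survives the move.* Consider the grid consisting of $\eta_+$ and the points $2^j\eta_-<\eta_+$, $j\ge0$. Let $\vartheta$ be independent and uniform on $[\Delta(1)/4,\Delta(1)/2]$. Let $\eta_*$ be the largest grid point with $D\le\vartheta$, or $\eta_-$ if there is none. Put $z_*=E_N+i\eta_*$. Since $\eta\,\Im G_{vv}$ increases with $\eta$, we have $D(\eta_*)\ge\vartheta/2$ with high probability.

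The move has rank at most two, so it changes $D(\eta)$ by at most $4/(N\eta)$. The same bound holds for the minimum of $D$ over grid points $\ge\eta$. Use the same $\vartheta$ before and after the move. Then $\eta_*$ changes only if $\vartheta$ lies between such a minimum and its modified value. Summing over the grid,
$$\mathbb P(\widetilde\eta_*\ne\eta_*)\le C/(N\eta_-)\to0.\tag{4.2}$$

*The imaginary part at the stopping scale.* Given $\mathcal G$ and $\vartheta$, let $\psi$ be a centred real Gaussian vector with covariance $\Im G(z_*)$. By (H1), $\|\psi\|^2/N$ is tight. Also $\mathbb E\|(H-E_N)\psi\|^2\le N\eta_+$. So Theorem 3.1 applies.

By (P), the empirical law of $(\mathcal G,o,\psi_o)$ is asymptotically the law, over $o$ and $\gamma$, of $(\mathcal G,o,\gamma\sqrt{\Im G_{oo}(z_*)})$. A scale mixture of centred Gaussians is Gaussian only if the scale is constant. Hence
$$\Im G_{oo}(z_*)-\sigma_N^2\,\Im g^N\to0\quad\text{in probability},\qquad\sigma_N:=\Delta^{-1}(D(\eta_*)).\tag{4.3}$$
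Here $\sigma_N$ is well defined with high probability, tight, and bounded away from zero.

*Three values determine the resolvent.* Make the move twice at $o$, with parameters $\tau_1,\tau_2$. By (M), (4.3) holds for all three operators. By (4.2), they have the same $z_*$ with high probability, and the same $\sigma_N$ up to $o(1)$. The numbers $0,\tau_1,\tau_1+\tau_2$ are a.s. distinct; in (ER) this uses (R2).

Work on $\{o\in\mathcal C\}$ and pass to a joint subsequential limit. Let $X$ be the limit of $-1/G_{oo}(z_*)$ in the Riemann sphere, and let $x=-1/g_{oo}\in\mathbb C_+$. By (4.1) and (4.3),
$$\Im\frac1{\tau-X}=\sigma^2\,\Im\frac1{\tau-x}>0$$
for each $\tau\in\{0,\tau_1,\tau_1+\tau_2\}$ different from $X$. Positivity forces $X\in\mathbb C_+$.

The quadratic polynomials $\sigma^2|\tau-X|^2/\Im X$ and $|\tau-x|^2/\Im x$ now agree at three points, so they coincide. Thus $X=x$ and $\sigma=1$. In particular $D(\eta_*)\to\Delta(1)>\vartheta$, which is possible only if $\eta_*=\eta_-$ with high probability. ∎

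Since $N\eta_-$ may diverge arbitrarily slowly, we also have, for every $\varepsilon>0$,
$$\lim_{L\to\infty}\limsup_N\ \mathbb P\big(|G_{oo}(E_N+iL/N)-g^N|>\varepsilon,\ o\in\mathcal C\big)=0.\tag{4.4}$$
Write $\rho=\rho(E)$, and on $\{o\in\mathcal C\}$ define
$$W_N(w)=\frac{G_{oo}\big(E_N+w/(\pi\rho N)\big)-\Re g^N}{\Im g^N}.$$
By (4.4) and the Schwarz–Pick lemma, the $W_N$ are tight as holomorphic maps $\mathbb C_+\to\mathbb C_+$. Every limit $W$ satisfies $W(iL)\to i$ in probability as $L\to\infty$.

## 5. The microscopic limit

**Proposition 5.1.** *Assume* (H1) *and*
$$\Im G_{oo}(E_N+i/N)\,1_{o\in\mathcal C}\quad\text{is uniformly integrable.}\tag{H2}$$
*Then the points $x_k=\pi\rho N(\lambda_k-E_N)$ converge in distribution to $\mathrm{Sine}_1$. For each $L$, uniformly over $k$ with $|\lambda_k-E_N|\le L/N$, the empirical law of $\psi_k(o)$ converges in $\mathcal W_2$, in probability, to the law of $\gamma\sqrt{\Im g_{oo}/(\pi\rho)}$.*

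### Step 1: eigenvectors

Let $\psi$ be any vector with $\|\psi\|^2=N$ in the span of the $\psi_k$ with $|\lambda_k-E_N|\le L/N$. If the span is trivial, take $\psi=0$. Then
$$\psi_v^2\le(1+L^2)\,\Im G_{vv}(E_N+i/N)\,1_{v\in\mathcal C}.$$
By (H2), no second moment is lost in the limit. When $\psi\ne0$, the limit in Theorem 3.1 is therefore $Q_\sigma$ with $\sigma^2=1/(\pi\rho)$. Choosing for $\psi$ the eigenvector farthest from this limit proves the second assertion.

### Step 2: the limiting pair $(s,W)$

Order the points by increasing $|x_k|$. By (H1), $\sup_{L\ge1}L^{-1}\#\{k:|x_k|\le L\}$ is tight. Pass to a subsequence along which the point process converges to some $\Xi=\sum\delta_{x_k}$. It suffices to identify $\Xi$.

Condition on $o\in\mathcal C$. This does not affect the law of $\Xi$, because $|\mathcal C|/N$ tends to a positive constant. The representing measure of $W_N$ is $\sum_k(\gamma_k^N)^2\delta_{x_k}$, where
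$$\gamma_k^N=\psi_k(o)\sqrt{\pi\rho/\Im g^N}.$$

Apply Step 1 to fixed linear combinations of finitely many $\psi_k$, and use the Cramér–Wold theorem. The empirical joint law of the neighbourhood of $o$ and these $\gamma^N_k$ has a deterministic limit. Thus, in a joint subsequential limit, the $\gamma_k$ are i.i.d. standard normal, and $T$, $\Xi$ and $(\gamma_k)$ are independent.

The limit $W$ has representing measure $\sum\gamma_k^2\delta_{x_k}$. It has no linear term, because $W(iL)\to i$. Define
$$s(w)=W(w)-\sum_k\frac{\gamma_k^2-1}{x_k-w}.$$
Given $\Xi$, the series converges a.s. and in $L^2$, and its variance at $w=iL$ tends to zero. So $s$ is a Herglotz function with representing measure $\Xi$, and
$$s'(w)=\sum_k(x_k-w)^{-2},\qquad s(iL)\to i\ \text{ in probability}.$$
These two properties show that $s$ is a function of $\Xi$. Hence $(s,W)$ is independent of $T$, and
$$\mathbb E[W\mid\Xi]=s,\qquad\mathbb E\big[(W-s)(z)\,(W-s)(w)\mid\Xi\big]=2\,\frac{s(z)-s(w)}{z-w}.\tag{5.1}$$
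By the counting bound above, the finite-$N$ sums $\sum_k(x_k-w)^{-2}$ converge to $s'$.

### Step 3: rotation invariance

For $\theta\in\mathbb R/\pi\mathbb Z$ put
$$\mathcal R_\theta(s,W)=\Big(s-\partial_w\log(\cos\theta-W\sin\theta),\ \ \frac{W\cos\theta+\sin\theta}{\cos\theta-W\sin\theta}\Big).$$
This is a continuous group action. It is the flow of
$$\dot s=W',\qquad\dot W=1+W^2.\tag{5.2}$$
We claim that the law of $(s,W)$ is invariant under every $\mathcal R_\theta$.

Make the move of Section 4.1 and pass to a joint limit. Write $g=g_{oo}$ and $\theta=-\arg(1+\tau g)$. Then
$$1+\tau(\Re g+W\Im g)=|1+\tau g|\,(\cos\theta-W\sin\theta).\tag{5.3}$$
By (4.1), $\widetilde W$ is the image of $W$ under a real Möbius map. This map fixes $i$ and has its pole where (5.3) vanishes. So $\widetilde W$ is the second component of $\mathcal R_\theta(s,W)$.

The move multiplies the characteristic polynomial by $1+(\tau+o(1))G_{oo}$. In (ER) there is a further factor $V_u-z$, which is negligible on the microscopic scale. Taking two logarithmic derivatives gives
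$$\widetilde s\,'=s'-\partial_w^2\log(\cos\theta-W\sin\theta).$$
By the Schwarz–Pick lemma, $|\partial_w\log(\cos\theta-W\sin\theta)|\le1/\Im w$. The normalization at $i\infty$ therefore fixes the constant of integration, and $(\widetilde s,\widetilde W)=\mathcal R_\theta(s,W)$.

Now $\theta$ is a function of $(T,\tau)$, so it is independent of $(s,W)$. Since $1+\tau g=(1-\tau\widetilde g)^{-1}$, it is also a function of $(\widetilde T,\tau)$. By (M) and Step 2, it is therefore independent of $(\widetilde s,\widetilde W)$, and this pair has the same law as $(s,W)$. Conditioning on $\theta$ shows that $\mathcal R_\theta$ preserves this law for almost every value taken by $\theta$.

The angles that preserve the law form a closed subgroup of the circle. Since $\tau g\notin\mathbb R$, we have $\theta\ne0$ a.s. Moreover $|\tau g|$ is arbitrarily small with positive probability:

* In (RR), $\tau$ can be small.
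* In (ER), $g$ is small when $o$ has many leaves whose potentials lie in a fixed compact set on one side of $E$.

So the subgroup is not discrete. It is the whole circle, as claimed.

### Step 4: loop equations

Fix $z\notin\mathbb R$, and put $P=1+s(z)^2$ and $\chi=(1+\varepsilon|P|^2)^{-q}$. Let $F$ be $\chi$ times a polynomial in finitely many values of $s$. We regard $F$ as a rational function of variables $s(w_j)$ that include $s(z)$ and $s(\bar z)$.

On compact subsets of $\mathbb C\setminus\mathbb R$, a Herglotz function and its derivatives are $O(1+|s(z)|)$. By (5.1), for $q$ large both $\Phi=F\cdot(W-s)(z)$ and its derivative along (5.2),
$$\dot\Phi=F\,\big(1+W(z)^2-W'(z)\big)+\sum_j\frac{\partial F}{\partial s(w_j)}\,W'(w_j)\,(W-s)(z),$$
are integrable. Invariance and Fubini's theorem give
$$0=\mathbb E[\Phi\circ\mathcal R_\theta-\Phi]=\theta\,\mathbb E\dot\Phi.$$
Averaging over the $\gamma_k$ with (5.1) gives exactly (1.1) for this $F$.

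It remains to remove the cutoff. Take $F=\bar P|P|^{2p-2}\chi$. Its partial derivatives are bounded by $C|s(z)||P|^{2p-2}\chi$, uniformly in $\varepsilon$. Since $|s(z)|^2\le1+|P|$, equation (1.1) gives
$$\mathbb E\big[|P|^{2p}\chi\big]\le C\,\mathbb E\big[(1+|P|)^{2p-1/2}\chi\big].$$
By Young's inequality, the left side is bounded uniformly in $\varepsilon$. So $s(z)$ has all moments.

Letting $\varepsilon\downarrow0$ now gives (1.1) for every polynomial $F$. By Theorem BH, $\Xi$ is $\mathrm{Sine}_1$. This proves Proposition 5.1. ∎

## 6. Proof of Theorem 1

### 6.1 Potentials with bounded density

Let $E_N=E$ be regular. We verify (H1) and (H2). The quantity $1/G_{vv}-V_v$ does not depend on $V_v$. So the average of $\Im G_{vv}$ over $V_v$ alone is at most a constant $C_0$.

For (H1) we use a spectral averaging argument in the spirit of [CGK]. Let $X=\eta\,\Im\operatorname{Tr}G(E+i\eta)$. Changing one potential changes $X$ by at most $2$. Hence, for $0\le\lambda\le1$,
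$$\mathbb E[Xe^{\lambda X}]=\eta\sum_v\mathbb E[\Im G_{vv}\,e^{\lambda X}]\le C_0e^4N\eta\;\mathbb Ee^{\lambda X}.$$
Integrating in $\lambda$ gives $\mathbb P(X>RN\eta)\le e^{-(R-C)N\eta}$. Sum over dyadic $\eta\ge1/N$, and use that $X$ increases with $\eta$. This proves (H1).

If $\Im G_{oo}>R$, then $\Im(-1/G_{oo})<1/R$, and the latter event does not depend on $V_o$. At $z=E+i/N$ this gives
$$\mathbb E\big[\Im G_{oo};\ \Im G_{oo}>R,\ o\in\mathcal C\big]\le C_0\,\mathbb P\big(\Im(-1/G_{oo})<1/R,\ o\in\mathcal C\big).$$
By the tightness of $W_N$, the variable $G_{oo}(E+i/N)$ is tight in the open half-plane on $\{o\in\mathcal C\}$. This proves (H2). Proposition 5.1 now gives Theorem 1(a).

### 6.2 No singular spectrum in the absolutely continuous phase

For part (b), spectral averaging is not available. We show instead that the absolutely continuous part accounts for all the mass. For the rest of Section 6 we work in model (ER), where $\Gamma_e$ has the same law as $g_{oo}$.

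**Lemma 6.1.** *There is a Borel set $\Sigma'\subset\Sigma$ of full Lebesgue measure in $\Sigma$ on which $\bar\mu:=\mathbb E[\mu_o1_{|T|=\infty}]$ equals $\rho(E)\,dE$.*

*Proof.* **A negative moment** (compare [AW2]). The function $\sqrt{g_{oo}(z)}$ takes values in the first quadrant. So $\mathbb E|g_{oo}|^{1/2}\le\sqrt2\,|\mathbb E\sqrt{g_{oo}}|$, and $\mathbb E\sqrt{g_{oo}}$ is a Herglotz function. Thus $\mathbb E|g_{oo}(E+i\eta)|^{1/2}$ is bounded as $\eta\downarrow0$, for almost every $E$. Fix a regular energy with this property, and let $z=E+i\eta$.

Put $\Upsilon(w)=(1+|w|^2)/\Im w$. Then $\Upsilon(-1/w)=\Upsilon(w)$, and $\Upsilon(w+b)\le2(1+|b|^2)\Upsilon(w)$ whenever $\Im b\ge0$.

Condition on $|T|=\infty$. Let $D\ge1$ be the number of infinite branches at $o$. Given $D$, they are i.i.d. copies of the conditioned tree. Write $\Upsilon_0=\Upsilon(g_{oo})$, $\Upsilon_j=\Upsilon(\Gamma_j)$, and
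$$B_j=2\Big(1+\Big|z-V_o+\sum_{e\ne j}\Gamma_e\Big|^2\Big).$$
Then $\Upsilon_0\le B_jΥ_j$ for each $j\le D$, and the two factors are independent given $D$. The $B_j$ have a positive moment that is bounded as $\eta\downarrow0$.

Use $j=2$ if $D\ge2$ and $\Upsilon_1>R$, and $j=1$ otherwise. For small $p>0$ this gives
$$\mathbb E\Upsilon_0^p\le CR^p+\Big(\mathbb E[B_1^p;D=1]+\mathbb E[B_2^p;D\ge2,\Upsilon_1>R]\Big)\,\mathbb E\Upsilon_0^p.$$
The left side is finite for $\eta>0$. Since $\mathbb P(D=1)<1$, Hölder's inequality makes the first term in the bracket uniformly less than $1$ for small $p$. The second is small for large $R$, because $\Upsilon_1$ has a finite limit by Lemma 2.2. Hence $\mathbb E\Upsilon_0^p$ stays bounded as $\eta\downarrow0$.

**Vertices with many infinite branches.** On $\{D\ge k\}$,
$$|g_{oo}|^2\le\Big(\max_{j\le k}\Im\Gamma_j\Big)^{-2}\le\prod_{j\le k}\Upsilon_j^{2/k}.$$
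So almost every $E\in\Sigma$ lies in one of the sets
$$\Sigma_k=\Big\{E\in\Sigma:\ \limsup_{\eta\downarrow0}\mathbb E\big[|g_{oo}(E+i\eta)|^2;D\ge k\big]<\infty\Big\}.$$

Let $F$ be a Borel set of full Lebesgue measure on which $\mathbb E\mu_o$ is absolutely continuous. On $F\cap\Sigma_k$, uniform integrability shows that $\mathbb E[\mu_o;D\ge k]$ has density $\pi^{-1}\mathbb E[\Im g_{oo}(E+i0);D\ge k]$. This is also the density of $\mathbb E[\mu_o^{\rm ac};D\ge k]$. Therefore a.s. $\mu_x$ is absolutely continuous on $F\cap\Sigma_k$ for every vertex $x$ with at least $k$ infinite branches.

**Propagation to neighbours** (an argument in the style of [JL]). The branches at $o$ are independent, and their averaged spectral measures are absolutely continuous on $F$. Condition on one branch and apply this to a null set carrying its singular part. It follows that the singular parts on $F$ of the spectral measures of different branches are a.s. mutually singular. This then holds at every vertex.

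Let $Z\subset F$ be a Lebesgue-null Borel set with $\mu_x(Z)=0$, and let $y\sim x$. We claim that $\mu_y(Z)=0$.

The range $\mathcal K$ of $1_Z(H_T)$ is orthogonal to $\delta_x$ and to $H_T\delta_x$, hence to $\chi=\sum_{v\sim x}\delta_v$. Let $H'$ be $H_T$ with the edges at $x$ removed. Then $\mathcal K$ reduces $H'$, and $H'=H_T$ on $\mathcal K$. By mutual singularity there is $Z_1\subset Z$ with $1_{Z_1}(H')\chi=1_Z(H')\delta_y$. For $f\in\mathcal K$,
$$\langle f,\delta_y\rangle=\langle f,1_Z(H')\delta_y\rangle=\langle1_{Z_1}(H')f,\chi\rangle=0.$$
This proves the claim.

An infinite $T$ contains a vertex with at least $k$ infinite branches. Propagating from that vertex shows that $\mu_o$ is absolutely continuous on $F\cap\Sigma_k$. Take $\Sigma'=F\cap\bigcup_k\Sigma_k$. ∎

### 6.3 Proof of Theorem 1(b)

By Lusin's theorem it suffices to prove that $\mathrm{err}_N\to0$ in measure on $K$. Here $K\subset\Sigma'$ is a compact set of regular energies on which $E\mapsto\Im g_{oo}(E+i0)\in L^1(\mathbb P)$ is continuous.

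**(H1) holds at most energies.** Let $M_N(E)=\sup_{\eta>0}N^{-1}\Im\operatorname{Tr}G(E+i\eta)$. The Hardy–Littlewood maximal inequality gives $|\{M_N>R\}|\le C/R$. Hence
$$\int_K\mathbb E\sqrt{M_N(E)}\,dE\le C.\tag{6.1}$$
From any sets $B_N\subset K$ of measure bounded below, we can therefore choose $E_N\in B_N$ satisfying (H1), and then a convergent subsequence. Consequently Proposition 4.1 applies in measure on $K$.

**No mass is lost at mesoscopic scales.** Let $1/N\ll\eta\le N^{-1/2}$ and $R'_N\to\infty$. Put $J(E)=\Im G_{oo}(E+i\eta)1_{o\in\mathcal C}$. Proposition 4.1 and Fatou's lemma give
$$\liminf_N\int_K\mathbb E[J;\,J\le R_N']\,dE\ge\pi\int_K\rho.$$
On the other hand, $\pi^{-1}\mathbb EJ(E)\,dE$ converges weakly to $\bar\mu$. Since $K$ is closed, Lemma 6.1 gives $\limsup_N\int_K\mathbb EJ\le\pi\int_K\rho$. Subtracting,
$$\int_K\mathbb E[J;\,J>R_N']\,dE\to0.\tag{6.2}$$

**(H2) holds at most energies.** Put $j(E)=\Im G_{oo}(E+i/N)1_{o\in\mathcal C}$ and $U_{N,R}(E)=\mathbb E[j(E);j(E)>R]$. Comparison of Poisson kernels gives
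$$\sup_{|E'-E|\le\eta}j(E')\le CN\eta\,J(E),\qquad\frac1\eta\int_{|E'-E|\le\eta}j(E')\,dE'\le CJ(E).$$
Given any $R_N\to\infty$, choose $\eta$ as above such that $R_N'=R_N/(CN\eta)\to\infty$. Then (6.2) yields
$$\int U_{N,R_N}(E')\,\frac{|K\cap[E'-\eta,E'+\eta]|}{\eta}\,dE'\to0.$$
By the Lebesgue density theorem, $U_{N,R_N}\to0$ in measure on $K$. Since $R_N$ was arbitrary,
$$\lim_{R\to\infty}\limsup_N\big|\{E\in K:U_{N,R}(E)>\delta\}\big|=0\qquad\text{for every }\delta>0.\tag{6.3}$$

**Conclusion.** Suppose that, along a subsequence, $\mathrm{err}_N>\varepsilon$ on sets $B_N\subset K$ of measure at least $\varepsilon$. By (6.3), choose $R_m$ and $N_m$ such that for $N\ge N_m$ the set $\{E\in K:U_{N,R_m}(E)>1/m\}$ has measure at most $2^{-m-2}\varepsilon$.

Using (6.1), choose $E_N\in B_N$ outside all these sets with $N_m\le N$, and with $\mathbb E\sqrt{M_N(E_N)}\le4C/\varepsilon$. Then (H1) and (H2) hold. Along a further subsequence, $E_N\to E\in K$. Proposition 5.1 and the continuity on $K$ give $\mathrm{err}_N(E_N)\to0$, a contradiction.

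Finally let $V=0$. Components with at most $n$ vertices have their eigenvalues in a fixed finite set. The other components outside $\mathcal C$ contain on average at most $(\varepsilon_n+o(1))N$ vertices, where $\varepsilon_n\to0$. So the set of energies within $L/N$ of an eigenvalue from outside $\mathcal C$ has expected Lebesgue measure tending to zero. Thus $\mathcal C$ may be replaced by the whole graph. ∎

## 7. Proof of Proposition 2

Let $m(z)$ be the Stieltjes transform of the deformed semicircle law. It solves Pastur's equation
$$m=\int\frac{N^{(0)}(dh)}{h-z-m}\tag{7.1}$$
and extends continuously to the real axis [Bi]. So $\Im m\ge2c>0$ on the closure of $\Omega=I+i(0,1]$. For $z$ in this closure, $m(z)$ is the only solution of (7.1) in $\mathbb C_+$, by the Schwarz lemma.

Put $\hat g(z)=\sqrt d\,g_{oo}(\sqrt d\,z)$. By (2.1),
$$\hat g=\frac1{h-z-S},\qquad S=\frac1d\sum_{j\le\mathrm{Poi}(d)}\hat g_j,$$
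where the $\hat g_j$ are i.i.d. copies of $\hat g$. The function $\delta_d(z)=\mathbb E\min(c,|S-m(z)|)$ is continuous on $\Omega$.

Suppose $\delta_d(z)\le c/2$. Then $|S-m|<c$ with probability at least $1/2$. Hence
$$\mathbb P(\Im\hat g\ge c')\ge c'\tag{7.2}$$
for some $c'>0$ independent of $d$ and $z$. The number of $j$ with $\Im\hat g_j\ge c'$ is then Poisson with mean at least $c'd$. So outside an event of probability $e^{-c''d}$ we have $\Im S\ge c'^2/2$ and $|\hat g|\le C$. If instead $\Im z=1$, then $|\hat g|\le1$ always.

Now let $d\to\infty$, with $z_d\in\Omega$ satisfying either $\delta_d(z_d)\le c/2$ or $\Im z_d=1$. With probability at least $1-de^{-c''d}$, all the $\hat g_j$ are bounded by $C$. By Chebyshev's inequality, $S-\mathbb E[\hat g;|\hat g|\le C]\to0$ in probability. Along a subsequence with $z_d\to z$, every limit of $S$ is therefore a constant that solves (7.1) and lies in $\mathbb C_+$. It equals $m(z)$, so $\delta_d(z_d)\to0$.

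For large $d$, it follows that $\delta_d<c/2$ on $I+i$, and that $\delta_d$ never equals $c/2$ on $\Omega$. By continuity, $\delta_d<c/2$ on all of $\Omega$. So (7.2) holds throughout $\Omega$. Letting $\Im z\downarrow0$ gives $\rho>0$ almost everywhere on $\sqrt d\,I$. ∎

Corollary 3 follows from Proposition 2 with $h=0$ and Theorem 1(b).

## References

[AB] A. Arras, C. Bordenave, *Existence of absolutely continuous spectrum for Galton–Watson random trees*, arXiv:2105.10177.

[AgL] A. Aggarwal, P. Lopatto, *Mobility edge for the Anderson model on the Bethe lattice*, preprint (2025).

[AL] D. Aldous, R. Lyons, *Processes on unimodular random networks*, Electron. J. Probab. 12 (2007).

[AS] N. Anantharaman, M. Sabri, *Quantum ergodicity on graphs: from spectral to spatial delocalization*, Ann. of Math. 189 (2019).

[AW1] M. Aizenman, S. Warzel, *The canopy graph and level statistics for random operators on trees*, arXiv:math-ph/0607021.

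[AW2] M. Aizenman, S. Warzel, *Resonant delocalization for random Schrödinger operators on tree graphs*, J. Eur. Math. Soc. 15 (2013).

[BH] P. Bourgade, J. Huang, *Loop equations characterize random matrix statistics*, arXiv:2607.07617.

[Bi] P. Biane, *On the free convolution with a semi-circular distribution*, Indiana Univ. Math. J. 46 (1997).

[BS] Á. Backhausz, B. Szegedy, *On the almost eigenvectors of random regular graphs*, Ann. Probab. 47 (2019).

[CGK] J.-M. Combes, F. Germinet, A. Klein, *Generalized eigenvalue-counting estimates for the Anderson model*, J. Stat. Phys. 135 (2009).

[DAKS] A. De Luca, B. Altshuler, V. Kravtsov, A. Scardicchio, *Anderson localization on the Bethe lattice: nonergodicity of extended states*, Phys. Rev. Lett. 113 (2014).

[DM] A. Dembo, T. McKenzie, *The Gaussian wave for graphs of finite cone type*, arXiv:2603.04386.

[GSV] D. Guo, S. Shamai, S. Verdú, *Mutual information and minimum mean-square error in Gaussian channels*, IEEE Trans. Inform. Theory 51 (2005).

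[HHW] Y. He, J. Huang, X. Wang, *Bulk universality of random regular graphs*, arXiv:2610.08127.

[HK] J. Henheik, A. Knowles, *Bernoulli flow for Erdős–Rényi graphs*, arXiv:2609.15566.

[J] S. Janson, *The probability that a random multigraph is simple*, Combin. Probab. Comput. 18 (2009).

[JL] V. Jakšić, Y. Last, *Spectral structure of Anderson type Hamiltonians*, Invent. Math. 141 (2000).

[K] A. Klein, *Extended states in the Anderson model on the Bethe lattice*, Adv. Math. 133 (1998).

[LL] S. Liu, P. Lopatto, *Mobility edge for the Anderson model on random regular graphs*, arXiv:2603.14230.

[MF] A. Mirlin, Y. Fyodorov, *Universality of level correlation function of sparse random matrices*, J. Phys. A 24 (1991).

[O1] OpenAI, *GOE bulk universality for fixed-degree random regular graphs*, preprint (2026), github.com/openai/math.

[O2] OpenAI, *Fixed-energy universality for weak Anderson disorder on random regular graphs*, preprint (2026), github.com/openai/math.

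[S] T. Shcherbina, *On universality of bulk local regime of the deformed Gaussian unitary ensemble*, arXiv:0804.2116.

[TMS] K. Tikhonov, A. Mirlin, M. Skvortsov, *Anderson localization and ergodicity on random regular graphs*, Phys. Rev. B 94 (2016).

[vdH] R. van der Hofstad, *Random Graphs and Complex Networks*, Vol. 2, Cambridge University Press, 2024.
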